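# Instance optimality without coarsening: adaptive space–time finite elements for the heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an adaptive finite element method for the heat equation that refines in space and time, never coarsens, and is instance optimal. It works in every dimension, for all polynomial degrees and for all data of finite energy. It needs no saturation assumption and no condition linking time steps to mesh sizes. The test meshes satisfy a condition resembling the compatibility of neighbouring meshes recently introduced for stochastic Galerkin methods. The counting argument also shows that the standard elliptic adaptive method is instance optimal in every dimension, with Dörfler marking or, given an interior node property, with maximum marking.

## 1. Introduction

An adaptive method is *instance optimal* if its error is at most a constant times the smallest error attainable with a fixed fraction of its unknowns, with constants independent of the data. This implies convergence at the best possible algebraic rate.

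### Previous results

For parabolic equations, the best known results are the following.

* Schwab and Stevenson [SS] proved optimal rates at linear cost for a method that needs wavelet bases in space.
* Stevenson, van Venetië and Westerdiep [SVW] asked to what extent such optimality holds with finite elements in space. They proved linear convergence under a saturation assumption, without rates.
* Feischl, Henríquez and Niederkofler [FHN] proved optimal rates for adaptivity in time alone.
* Feischl, Gräßle and Niederkofler [FGN] obtained instance optimality for a time-slab method with coarsening, with a proof outline and a partial Lean certificate. Their comparison meshes have graded time steps and satisfy a reverse CFL condition $h^2\lesssim\tau$. They assume a discrete initial value, a load that is piecewise $H^1$ in time, and $H^1$-stability of the $L^2$-projection.

For elliptic equations, Dörfler marking gives optimal rates [St1, CKNS, DS]. Instance optimality without coarsening is known for a modified maximum strategy in two dimensions [DKS, IP]. Li [Li] proved optimal rates for maximum marking in every dimension and records instance optimality beyond two dimensions as open.

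### Setting

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz polytope, and write $\|\cdot\|$ for $L^2$-norms. Let $V=H_0^1(\Omega)$ with norm $\|\nabla v\|$, let $Y=L^2(0,1;V)$, and let $X=Y\cap H^1(0,1;V')$. We consider
$$Bu:=\partial_tu-\Delta u=f=g-\operatorname{div}\mathbf g,\qquad u(0)=u_0,$$
where $g,\mathbf g,u_0$ are square integrable. Every $f\in Y'$ has this form. We give $X$ the equivalent Hilbert norm
$$\|x\|_X^2=\|Bx\|_{Y'}^2+\|x(0)\|^2=\|x\|_Y^2+\|\partial_tx\|_{Y'}^2+\|x(1)\|^2 .$$

Fix degrees $p,q\ge1$ and a triangulation $\mathcal T_0$ satisfying the matching condition of [St2]. A *mesh* is a conforming refinement of $\mathcal T_0$ by newest vertex bisection. Let $S(\mathcal T)\subset V$ be its Lagrange space of degree $p$.

A *multimesh* $\mathbf T$ assigns a mesh $\mathcal T_I$ to each of finitely many *active* dyadic subintervals $I$ of $I_0=(0,1)$, including $I_0$. The parent of an active interval $I$ must be active and carry a refinement of $\mathcal T_I$.

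Let $\Sigma_I$ be spanned by the two hat functions at the endpoints of $I$ on the uniform grid of width $|I|$, together with the polynomials of degree $\le q$ on $I$ that vanish at both endpoints, extended by zero. Put
$$X(\mathbf T)=\sum_I\Sigma_I\otimes S(\mathcal T_I),\qquad \#\mathbf T=\sum_I\#\mathcal T_I .$$

Intervals of length $2^{-i}$ have *level* $i$, and simplices of bisection generation $dj$ have *level* $j$. An *index* is a pair $\alpha=(I,T)$ of such objects. Its levels are always denoted by $i$ and $j$.

Let $\Delta_I$ be the $L^2$-projection onto the functions supported in $I$ that are polynomials of degree $\le q$ on both halves of $I$ and are orthogonal to $\mathbb P_q(I)$. On level $0$, omit the orthogonality. Define $\Delta_T$ likewise, with degree $p$ and the $2^d$ subsimplices of the next level. The projections $\Delta_\alpha=\Delta_I\otimes\Delta_T$ are mutually orthogonal and sum to the identity. Set
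$$d_\alpha^2=4^{-j}\|\Delta_\alpha g\|^2+\|\Delta_\alpha\mathbf g\|^2+\mathbf 1_{I=I_0}\|\Delta_Tu_0\|^2 .$$

Let $\Lambda(\mathbf T)$ consist of the indices $(I,T)$ with $I$ active and $T$ a union of elements of $\mathcal T_I$. The data oscillation and the total error are
$$\operatorname{osc}(\mathbf T)^2=\sum_{\alpha\notin\Lambda(\mathbf T)}d_\alpha^2,\qquad E(\mathbf T)^2=\min_{x\in X(\mathbf T)}\|u-x\|_X^2+\operatorname{osc}(\mathbf T)^2 .$$

### New results

**Theorem 1.** There is $\theta_*>0$ with the following property. For $0<\theta\le\theta_*$ and $k\ge k_0(\theta)$, the algorithm of Section 4 produces nested multimeshes $\mathbf T_\ell$, functions $u_\ell\in X(\mathbf T_\ell)$ and estimators $\eta_\ell$ such that:

1. $\|u-u_\ell\|_X+\operatorname{osc}(\mathbf T_\ell)\le C\eta_\ell$ and $\eta_{\ell+n}\le C\varrho^n\eta_\ell$.
2. $\eta_\ell\le C\,E(\mathbf T^*)$ for **every** multimesh $\mathbf T^*$ with $C\,\#\mathbf T^*\le\#\mathbf T_\ell$.
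3. At step $\ell$, the dimension of the linear system and the number of residual coefficients evaluated are at most $C\,\#\mathbf T_\ell$.

The constants $C$ and $\varrho<1$ depend only on $\mathcal T_0,p,q,\theta,k$.

This answers the question of [SVW] as regards the number of unknowns. Indeed, each of their trial spaces lies in a multimesh space of comparable size: give $I$ the overlay of the meshes of the nearby wavelets of its level. In particular, the competitors include sparse tensor products.

The competitors also cover all dyadic time-slab meshes, with no grading or CFL condition, up to a logarithmic factor. Suppose the slabs have length at least $2^{-L}$ and $N$ prisms in total. Give each dyadic $I$ that contains a slab the overlay of the meshes of the slabs in $I$. Then $\#\mathbf T\le(L+1)N$. Moreover $X(\mathbf T)$ contains the continuous slab functions of degrees $q,p$, because a hat with unequal sides is a combination of the symmetric hat of the longer slab and hats at endpoints of the shorter slab and its ancestors.

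The theorem does not assert linear arithmetic cost. Unlike the method of [FGN], ours solves for all times simultaneously.

The second result concerns the standard loop SOLVE–ESTIMATE–MARK–REFINE for $-\Delta u=f\in L^2(\Omega)$, with the spaces $S(\mathcal T)$ and the residual estimator $\eta(\mathcal T)$.

**Theorem 2.** For any $d$ and $p$, use one of the following strategies.

* **(a)** Dörfler marking of minimal cardinality up to a fixed factor, with parameter below the usual threshold (see Section 7). Marked elements are bisected once.
* **(b)** Maximum marking with any parameter in $(0,1]$. Marked elements and their face neighbours are bisected a fixed, sufficiently large number of times.

Then there is a constant $C$, independent of $f$, such that $\eta(\mathcal T_\ell)\le C\eta(\mathcal T^*)$ for every mesh $\mathcal T^*$ with $C(\#\mathcal T^*-\#\mathcal T_0)\le\#\mathcal T_\ell-\#\mathcal T_0$.

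To my knowledge, (a) is new even for $d=2$.

### Ideas

The first idea has a counterpart in the multimesh setting of Bespalov, Brunner, Freiszlinger and Praetorius [BBFP]. When each coefficient of an expansion has its own mesh, its residual lives on the overlay of the neighbouring meshes. If neighbouring meshes differ by at most $K$ generations, inverse estimates control this residual with a factor $2^{K/d}$. They impose this *$K$-compatibility* on the trial meshes of a stochastic Galerkin method and prove convergence.

We impose a similar bound between trial and test meshes, in one direction only, and with $K$ *negative*. The factor then becomes small. The error can therefore be estimated to any fixed relative accuracy on a family of comparable size, which replaces the saturation assumption. The extra elements are not fed back into the trial meshes.

The second idea changes the usual comparison argument [St1, GHS]. We intersect the competitor with a *later iterate of the algorithm*, so that each of its elements is charged only a bounded number of times. Common coarsenings of meshes also appear, in a different argument, in [DKS].

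Unless stated otherwise, constants in $\lesssim$ and $\simeq$ depend only on $\mathcal T_0,p,q$. We write $o(1)$ for a quantity that tends to $0$ as $k\to\infty$, uniformly in the meshes and the data.

## 2. Frames and lower sets

We use the following facts about bisection [BDD, St2].

* The simplices of level $j$ form a mesh $\mathcal U_j$. All simplices are uniformly shape regular, and those of level $j$ have diameter $\simeq2^{-j}$.
* Identify a mesh with the set of simplices bisected to produce it. This set has $\#\mathcal T-\#\mathcal T_0$ members. Union and intersection give the overlay $\mathcal T\vee\mathcal T'$ and the finest common coarsening $\mathcal T\wedge\mathcal T'$, and both are meshes. (Each element of $\mathcal T\wedge\mathcal T'$ belongs to $\mathcal T$ or $\mathcal T'$, and each vertex belongs to both, so no vertex hangs.)
* *Closure estimate.* Starting from $\mathcal T_0$, repeated marking, bisection and conforming closure add at most a constant times the total number of marked elements. In particular, conforming closure enlarges any bisection partition by a bounded factor.

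Put $S_j=S(\mathcal U_j)$ and $S_{-1}=\{0\}$, and let $Q_j$ be the $L^2$-projection onto $S_j$. Write $\|\cdot\|_s$ for the norms of $V',L^2,V$ when $s=-1,0,1$. The multilevel norm equivalence [Os] and duality give
$$\|v\|_s^2\simeq\sum_{j\ge0}4^{sj}\|(Q_j-Q_{j-1})v\|^2. \tag{1}$$

**Lemma 3.** There is $m\ge1$ such that each simplex $T$ of level $j$ carries a vector $\psi_T$ of boundedly many functions in $S_{j+m}\cap S_{j-1}^\perp$ and a vector $c_T$ of functionals vanishing on $S_{j-1}$. Both are supported within distance $C2^{-j}$ of $T$. For $s=-1,0,1$,
$$v=\sum_Tc_T(v)\cdot\psi_T,\qquad \sum_T4^{sj}|c_T(v)|^2\lesssim\|v\|_s^2,\qquad \Big\|\sum_Ta_T\cdot\psi_T\Big\|_s^2\lesssim\sum_T4^{sj}|a_T|^2 .$$
The same holds on $(0,1)$ with degree $q$, no boundary conditions and $s=0,1$. There we write $\sigma_I$ and $c_I$.

*Proof.* Let $b_z$ be the nodal basis of $S_j$. For each node $z$ choose $T_z\in\mathcal U_j$ containing it. By density and affine scaling, for a fixed large $m$ there is $b_z^*\in S_{j+m}$, supported in $T_z$, with $(P,b_z^*)=P(z)$ for all $P\in\mathbb P_p$ and $\|b_z\|\|b_z^*\|\lesssim1$.

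Then $J_jv=\sum_z(v,b_z^*)b_z$ is a local, uniformly $L^2$-bounded projection onto $S_j$. Its adjoint $J_j^*$ maps into $S_{j+m}$ and vanishes on $S_j^\perp$. With $J_{-1}=0$, define
$$D_j=(1-J_{j-1}^*)(1-J_{j-1})-(1-J_j^*)(1-J_j).$$
This operator is local, uniformly bounded and self-adjoint. It vanishes on $S_{j-1}$ and maps into $S_{j+m}$. Hence its range is orthogonal to $S_{j-1}$, and $D_j=D_j(Q_{j+m}-Q_{j-1})$. Also, $\sum_{j\le n}D_jv=v$ for $v\in S_n$.

Expand $D_jv=\sum_\nu c_\nu(v)\beta_\nu$ in the $L^2$-normalised nodal basis $(\beta_\nu)$ of $S_{j+m}$, and put $\psi_\nu=(1-J_{j-1}^*)\beta_\nu$. Since $J_{j-1}^*D_j=0$, we have $D_jv=\sum_\nu c_\nu(v)\psi_\nu$. Assign each node $\nu$ to a simplex of level $j$ containing it.

On level $j$ we have $\sum_\nu|c_\nu(v)|^2\lesssim\|(Q_{j+m}-Q_{j-1})v\|^2$. Any sum $\sum_\nu a_\nu\psi_\nu$ lies in $S_{j+m}\cap S_{j-1}^\perp$ and has $L^2$-norm $\lesssim|a|$. Both inequalities now follow from (1), and the expansion follows by density. The proof on $(0,1)$ is the same. ∎

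For $\alpha=(I,T)$ put
$$w_\alpha=\max(2^j,2^{i-j}),\qquad \Psi_\alpha=w_\alpha^{-1}\,\sigma_I\otimes\psi_T,\qquad x_\alpha=w_\alpha\,(c_I\otimes c_T)(x).$$
Since $X=(L^2\otimes V)\cap(H^1\otimes V')$, taking tensor products gives
$$x=\sum_\alpha x_\alpha\cdot\Psi_\alpha,\qquad \sum_\alpha|x_\alpha|^2\lesssim\|x\|_X^2,\qquad \Big\|\sum_\alpha a_\alpha\cdot\Psi_\alpha\Big\|_X^2\lesssim\sum_\alpha|a_\alpha|^2. \tag{2}$$
By duality, $\sum_\alpha|\rho(\Psi_\alpha)|^2\lesssim\|\rho\|_{X'}^2$ for $\rho\in X'$.

Let $A_0=\{I_0\}\times\mathcal T_0$. A finite set $A\supset A_0$ of indices is *lower* if it is closed under replacing $I$ or $T$ by its parent on the previous level. Unions and intersections of lower sets are lower. The set $\Lambda(\mathbf T)$ is lower, and $\#\Lambda(\mathbf T)\le2\#\mathbf T$.

Call $T'$ *$r$-near* $T$ if $|j'-j|\le r$ and $\operatorname{dist}(T',T)\le r2^{-j}$, and likewise for intervals. Let $N_r(A)$ consist of the indices that are $r$-near a member of $A$ in both components. Then $\#N_r(A)\le C_r\#A$. If $A$ is lower, so is $N_r(A)$: the parent of $T'$ is $r$-near the parent of $T$, or $T$ itself when $j=0$.

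For a lower set $A$, define a multimesh $\mathbf T_A$ as follows. An interval $I$ is active if it occurs in $N_r(A)$. Its mesh is the coarsest one in which every $T$ with $(I,T)\in N_r(A)$ is a union of elements. Put $X_A=X(\mathbf T_A)$. Then $\mathbf T_A$ increases with $A$, we have $A\subset\Lambda(\mathbf T_A)$, and $\#\mathbf T_A\simeq\#A$ by the closure estimate. The next lemma fixes $r$.

**Lemma 4.** For a sufficiently large constant $r$:

1. The components of $\Psi_\alpha$ belong to $X_A$ for every $\alpha\in A$.
2. If $v\in S(\mathcal T)$ and $c_T(v)\ne0$, then $T$ is $r$-near a simplex that is a union of elements of $\mathcal T$.
3. If $x\in X(\mathbf T)$, then $x_\alpha=0$ outside $N_r(\Lambda(\mathbf T))$.

*Proof.* (1) Each component of $\sigma_I$ is a sum of functions from spaces $\Sigma_{I'}$, with $I'$ of level $i+m$ and $r$-near $I$. The mesh on each such $I'$ resolves all simplices of level $j+m$ in the support of $\psi_T$.

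(2) For $j=0$, take $T$ itself. For $j\ge1$, suppose $v$ is a polynomial on all simplices of level $j-1$ that meet the support of $c_T$. Then it agrees there with its interpolant in $S_{j-1}$, so $c_T(v)=0$. Hence one of these simplices is bisected in $\mathcal T$.

(3) It suffices to take $x=\phi\otimes v$ with $\phi\in\Sigma_{I'}$ and $v\in S(\mathcal T_{I'})$. If $c_I(\phi)\neq0$, then $i\le i'$, and $I$ is $r$-near the ancestor $I''$ of $I'$ on level $i$. Since $v\in S(\mathcal T_{I''})$, part 2 applies. ∎

The truncated data are $g_A=\sum_{\alpha\in A}\Delta_\alpha g$, likewise $\mathbf g_A$, and
$$f_A=g_A-\operatorname{div}\mathbf g_A,\qquad u_{0,A}=\sum_{(I_0,T)\in A}\Delta_Tu_0 .$$
By (1), $\sum_T4^j\|\Delta_Tv\|^2\le\|v\|^2+\sum_{j\ge1}4^j\|v-Q_jv\|^2\lesssim\|\nabla v\|^2$. The Cauchy–Schwarz inequality therefore gives
$$\|f-f_A\|_{Y'}^2+\|u_0-u_{0,A}\|^2\lesssim\sum_{\alpha\notin A}d_\alpha^2. \tag{3}$$

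## 3. Compatible test meshes

The *neighbours* of $I$ are $I$ and the adjacent intervals of the same level. For a multimesh $\mathbf T$, let $\mathcal T[I]$ be the overlay of the meshes of the active neighbours of $I$, whenever there are any.

Borrowing the term from [BBFP], call a multimesh $\mathbf S$ *$K$-compatible with* $\mathbf T$ if all these $I$ are active in $\mathbf S$ and
$$\operatorname{gen}T'-\operatorname{gen}T\le K\quad\text{for all overlapping }T\in\mathcal S_I,\ T'\in\mathcal T[I].$$

Let $\mathcal T^{+1}$ be obtained by bisecting each element of $\mathcal T$ $d$ times and taking the conforming closure. Let $\mathcal T^{+k}$ be the $k$-fold iterate. Then $\mathcal S_I=\mathcal T[I]^{+k}$ defines a $(-dk)$-compatible multimesh, and $\#\mathbf S\lesssim C^k\#\mathbf T$.

For $\mathbf T=\mathbf T_A$, call this multimesh $\mathbf S_A$, and define the test space
$$Y_A=\bigoplus_{I\text{ active in }\mathbf S_A}\operatorname{ran}\Delta_I\otimes S(\mathcal S_I).$$
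Let $P_A$ be the $Y$-orthogonal projection onto $Y_A$, and let $R=(-\Delta)^{-1}$ be the Riesz map.

Call $F\in V'$ *discrete on* $\mathcal T$ if $F(v)=(a,v)+(\mathbf b,\nabla v)$, where $a$ and $\mathbf b$ are piecewise polynomials of degree $\le p$ on $\mathcal T$.

**Lemma 5.** If $F$ is discrete on $\mathcal T$, then $\operatorname{dist}_V(RF,S(\mathcal T^{+k}))\le o(1)\|F\|_{V'}$.

*Proof.* Given $v\in V$, add face and element bubbles to its Scott–Zhang interpolant so as to match its moments of order $\le p$ on all interior faces and all elements. This standard construction gives $w\in V$, piecewise polynomial of degree $\le p+d+1$, with $\|\nabla w\|\lesssim\|\nabla v\|$. Elementwise integration by parts shows that $F(w)=F(v)$.

Let $w_n\in S(\mathcal T^{+n})$ be the Lagrange interpolant of $w$. The local mesh size of $\mathcal T^{+n}$ is at most $2^{-n}$ times that of $\mathcal T$. An interpolation estimate on $\mathcal T^{+n}$ and an inverse estimate on $\mathcal T$ thus give $\|\nabla(w-w_n)\|\lesssim2^{-n}\|\nabla w\|$. Therefore
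$$\|F\|_{V'}\lesssim\|F\|_{S(\mathcal T^{+n})'}+2^{-n}\|F\|_{V'} .$$
For a fixed large $n$, we obtain
$$\|F\|_{V'}\le C_1\|F\|_{S(\mathcal T^{+n})'} . \tag{4}$$

Let $z\in S(\mathcal T^{+n})$ be the Galerkin approximation of $RF$. By (4) and orthogonality, $\|RF-z\|_V^2\le(1-C_1^{-2})\|RF\|_V^2$. The function $RF-z$ is the Riesz representative of a functional that is discrete on $\mathcal T^{+n}$. We may therefore apply the argument $\lfloor k/n\rfloor$ times. ∎

**Lemma 6.** For all data and all $x\in X_A$,
$$\|(1-P_A)R(f_A-Bx)\|_Y\le o(1)\|f_A-Bx\|_{Y'} .$$

*Proof.* Choose an orthonormal basis $\xi_I$ of each $\operatorname{ran}\Delta_I$. This decomposes $Y$ and $Y'$ orthogonally, and $R$ and $P_A$ act componentwise. By Lemma 5, it suffices to show that the $\xi_I$-components of $f_A-Bx$ are discrete on $\mathcal T[I]$, and vanish if $I$ has no active neighbour.

For $f_A$ this follows from the definition of $\mathbf T_A$. For $Bx$, take $x=\phi\otimes v$ with $\phi\in\Sigma_{I'}$ and $v\in S(\mathcal T_{I'})$. The functions $\phi$ and $\phi'$ are polynomials on intervals of level $i'$. Hence $(\phi,\xi_I)$ and $(\phi',\xi_I)$ vanish unless $i\le i'$ and $I$ overlaps the support of $\phi$. In that case the ancestor of $I'$ on level $i$ is an active neighbour of $I$, so $v\in S(\mathcal T[I])$. ∎

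## 4. The algorithm

Fix $0<\theta\le1/2$ and $k\in\mathbb N$. Start from $A_0$. Given $A=A_\ell$, perform the following steps.

**SOLVE.** As in [An, SVW], let $u_A\in X_A$ minimise
$$\|f_A-Bx\|_{Y_A'}^2+\|u_{0,A}-x(0)\|^2 .$$
For large $k$ the minimiser is unique, by Lemma 6 with zero data. Put $\mu=P_AR(f_A-Bu_A)$, $e_0=u_{0,A}-u_A(0)$, and
$$\rho_A(x)=\langle Bx,\mu\rangle+(x(0),e_0).$$
The pair $(\mu,u_A)$ solves a linear saddle point system on $Y_A\times X_A$. The optimality condition says that $\rho_A$ vanishes on $X_A$.

**ESTIMATE.** Put $D=N_r(\Lambda(\mathbf S_A))$ and
$$Z=N_k(D)\cup\{(I,T):\sigma_I(0)\ne0,\ |i-2j|\le k,\ (I_0,T)\in N_k(D)\}.$$
Let $\tilde d$ be the restriction of $(d_\alpha)_{\alpha\notin A}$ to a finite set carrying at least the fraction $1-1/k$ of its squared norm. For $\alpha\notin A$, define
$$\eta_\alpha^2=\mathbf 1_{\alpha\in Z}|\rho_A(\Psi_\alpha)|^2+|(u_A)_\alpha|^2+k\tilde d_\alpha^2 .$$
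Write $\eta(M)^2$ for the sum over $\alpha\in M\setminus A$, and $\eta^2$ for the full sum. Record $\mathbf T_\ell=\mathbf T_A$, $u_\ell=u_A$ and $\eta_\ell=\eta$. If $\eta=0$, stop and regard the sequence as constant from then on.

**MARK.** For $\nu=1,2,4,\dots$, maximise
$$\eta(M)^2-\theta\eta^2\,\#M/\nu$$
over the sets $M$ disjoint from $A$ for which $A\cup M$ is lower. Accept the first maximiser whose value is at least $\theta\eta^2$.

**REFINE.** Put $A_{\ell+1}=A\cup M$.

The sequence $(\eta_\alpha)$ has finite support. Each maximisation is therefore a finite maximum-weight closure problem, which is solved by one minimum cut [Pi]. A suitable $\tilde d$ can be found in finitely many steps from the coefficients and $L^2$-norms of the data, because Parseval's identity bounds the tail. We do not bound the cost of this step, which involves only the data.

Suppose that $M^*$ is admissible in MARK and $\eta(M^*)^2\ge2\theta\eta^2$. Such sets exist because the support is finite. Every $\nu\ge\#M^*$ leads to acceptance, so the accepted $\nu$ is at most $2\#M^*$. The accepted value is nonnegative, so $\#M\le\nu/\theta$. Thus
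$$\eta(M)^2\ge\theta\eta^2,\qquad \#M\le\frac2\theta\,\#M^* . \tag{5}$$

The numbers $\dim X_A$, $\dim Y_A$ and $\#Z$ are at most $C_k\#A$. By Lemma 4, so is the number of nonzero $(u_A)_\alpha$. This proves part 3 of Theorem 1.

## 5. Accuracy of the estimator

**Lemma 7.** $\displaystyle\sum_{\alpha\notin Z}|\rho_A(\Psi_\alpha)|^2\le o(1)\big(\|\mu\|_Y^2+\|e_0\|^2\big)$.

*Proof.* Let $\xi_T$ be an orthonormal basis of $\operatorname{ran}\Delta_T$. Consider the systems
$$\psi_T,\quad 2^{-j}\nabla\psi_T,\quad\xi_T\quad\text{in space},\qquad \sigma_I,\quad2^{-i}\sigma_I',\quad\xi_I\quad\text{in time}.$$
In each system, a function of level $j$ is piecewise polynomial on level $j+m$, has norm $\lesssim1$, and is supported within $C2^{-j}$ of its index. It has mean zero unless its index is within $C2^{-j}$ of the boundary.

*Step 1: Gram matrices.* For two such systems on the same domain, the block of the Gram matrix between levels $j\le j'$ has norm $\lesssim2^{-(j'-j)/2}$. This is the usual strengthened Cauchy–Schwarz inequality.

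To see it, let $v$ be a combination of the functions of level $j$, and pair it with those of level $j'$. The functions near the faces of the grid of level $j+m$, including the boundary, lie in a strip of width $C2^{-j'}$. On that strip $v$ has norm $\lesssim2^{-(j'-j)/2}\|v\|$. The remaining functions have mean zero and lie where $v$ is a polynomial. By the Poincaré and inverse inequalities, their pairings have $\ell^2$-norm $\lesssim2^{-(j'-j)}\|v\|$.

Consequently each Gram matrix is bounded, and deleting the blocks with $|j-j'|>n$ changes it by $O(2^{-n/2})$. If $k\ge C2^n$, the remaining nonzero entries join $k$-near indices. So each Gram matrix is within $o(1)$, in operator norm, of a matrix that joins only $k$-near indices. The same then holds for tensor products of a temporal and a spatial Gram matrix.

*Step 2: the term with $\mu$.* By Lemmas 3 and 4,
$$\mu=\sum_{(I',T')\in D}a_{I',T'}\cdot\big(\xi_{I'}\otimes2^{-j'}\psi_{T'}\big),\qquad |a|\lesssim\|\mu\|_Y .$$
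The matrix that maps $a$ to $(\langle B\Psi_\alpha,\mu\rangle)_\alpha$ has the entries
$$\frac{2^{i-j}}{w_\alpha}\,(2^{-i}\sigma_I',\xi_{I'})\;2^{j-j'}(\psi_T,\psi_{T'})\;+\;\frac{2^j}{w_\alpha}\,(\sigma_I,\xi_{I'})\,(2^{-j}\nabla\psi_T,2^{-j'}\nabla\psi_{T'}).$$
Both fractions are diagonal factors of size at most $1$. The matrix $2^{j-j'}(\psi_T,\psi_{T'})$ vanishes for $|j-j'|>m$, so it is bounded and joins only $k$-near indices for large $k$. By Step 1, the part of the image of $a$ outside $N_k(D)$ has norm $o(1)\|\mu\|_Y$.

*Step 3: the initial term.* The function $e_0$ is a combination of the $\xi_{T'}$ with $(I_0,T')\in D$. By Step 1, the sequence $(\psi_T,e_0)$ has norm $\lesssim\|e_0\|$, and its part with $(I_0,T)\notin N_k(D)$ has norm $o(1)\|e_0\|$.

On each level, $\sigma_I(0)\neq0$ for boundedly many $I$, and $|\sigma_I(0)|\lesssim2^{i/2}$. Hence
$$|(\Psi_\alpha(0),e_0)|\lesssim2^{-|i-2j|/2}\,|(\psi_T,e_0)| .$$
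Summing the squares over those $\alpha\notin Z$ with $\sigma_I(0)\ne0$ gives $o(1)\|e_0\|^2$. ∎

Let $\bar u_A$ be the $X$-orthogonal projection of $u$ onto $X_A$. Define the tail and the ideal indicators by
$$t(A)=\sum_{\alpha\notin A}\big(|u_\alpha|^2+kd_\alpha^2\big),\qquad \bar\eta_\alpha^2=|(u-\bar u_A,\Psi_\alpha)_X|^2+|(\bar u_A)_\alpha|^2+kd_\alpha^2\quad(\alpha\notin A).$$
Since $\sum_{\alpha\in A}u_\alpha\cdot\Psi_\alpha\in X_A$, (2) gives
$$\|u-\bar u_A\|_X^2\lesssim t(A),\qquad \sum_{\alpha\notin A}\bar\eta_\alpha^2\lesssim t(A). \tag{6}$$

**Lemma 8.** $\displaystyle\|u_A-\bar u_A\|_X^2+\sum_{\alpha\notin A}|\eta_\alpha-\bar\eta_\alpha|^2\le o(1)\,t(A)$.

*Proof.* Put
$$\rho(x)=(u-u_A,x)_X=\langle Bx,R(f-Bu_A)\rangle+(x(0),u_0-u_A(0)).$$
The right side of (3) is at most $t(A)/k$. Together with Lemma 6, this gives
$$\|\rho-\rho_A\|_{X'}\le o(1)\big(t(A)^{1/2}+\|u-u_A\|_X\big).$$
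For $x=\bar u_A-u_A\in X_A$ we have $\|x\|_X^2=\rho(x)=(\rho-\rho_A)(x)$. By (6), $\|u-u_A\|_X\lesssim t(A)^{1/2}+\|x\|_X$. Absorbing $\|x\|_X$ for large $k$, we obtain
$$\|u_A-\bar u_A\|_X+\|(u-\bar u_A,\cdot)_X-\rho_A\|_{X'}\le o(1)\,t(A)^{1/2}.$$
It follows also that $\|\mu\|_Y^2+\|e_0\|^2\lesssim t(A)$.

Now compare the three terms of $\eta_\alpha$ and $\bar\eta_\alpha$ in $\ell^2$. For the first, use (2) and Lemma 7. For the second, use (2). For the third, use $k\sum_{\alpha\notin A}|d_\alpha-\tilde d_\alpha|^2\le t(A)/k$. ∎

**Lemma 9.** There is $C_2\ge1$, independent of $k$, such that for all large $k$, all lower sets $A$ and all sets $M$ of indices,
$$\eta^2\le C_2\,t(A),\qquad t(A)\le C_2\big(t(A\cup M)+\eta(M)^2\big). \tag{7}$$
In particular, $t(A)\le C_2\eta^2$.

*Proof.* The first inequality follows from (6) and Lemma 8. For the second, let $e=u-\bar u_A$. Since $e\perp X_A$,
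$$\|e\|_X^2=(e,u)_X=\sum_{\alpha\notin A}u_\alpha\cdot(e,\Psi_\alpha)_X\le\bar\eta(M)\,t(A)^{1/2}+C\|e\|_X\,t(A\cup M)^{1/2}.$$
Writing $u_\alpha=(\bar u_A)_\alpha+e_\alpha$ on $M\setminus A$, we also get
$$t(A)\le t(A\cup M)+2\bar\eta(M)^2+C\|e\|_X^2 .$$
Young's inequality yields $t(A)\lesssim t(A\cup M)+\bar\eta(M)^2$. Replace $\bar\eta$ by $\eta$ using Lemma 8, and absorb the term $o(1)t(A)$. The last claim is the case where $M$ contains all indices. ∎

## 6. Proof of Theorem 1

Put $\theta_*=1/(4C_2^2)$. Lemmas 8 and 9, together with (6) and $A\subset\Lambda(\mathbf T_A)$, give
$$\|u-u_\ell\|_X^2+\operatorname{osc}(\mathbf T_\ell)^2\lesssim t(A_\ell)\simeq\eta_\ell^2 .$$

**Linear convergence.** We follow the contraction argument of [CKNS]. Let $A'=A\cup M$ be one step of the algorithm. By (5) and (7), $\eta(M)^2\ge\theta t(A)/C_2$. For $k\ge k_0(\theta)$, Lemma 8 then gives
$$\bar\eta(M)^2\ge\gamma\,t(A),\qquad\gamma=\theta/(4C_2).$$

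Put $\delta=\|\bar u_{A'}-\bar u_A\|_X$ and $\zeta(A)=\sum_{\alpha\notin A}(|(\bar u_A)_\alpha|^2+kd_\alpha^2)$. Let $\zeta_M$ be the part of this sum over $M$.

For $\alpha\in M$ we have $\Psi_\alpha\in X_{A'}$, so $(u-\bar u_A,\Psi_\alpha)_X=(\bar u_{A'}-\bar u_A,\Psi_\alpha)_X$. By (2),
$$\bar\eta(M)^2\le\zeta_M+C\delta^2,\qquad \zeta(A')^{1/2}\le(\zeta(A)-\zeta_M)^{1/2}+C\delta .$$
Thus for each $\lambda>0$ there is $\Gamma\ge1$ with
$$\zeta(A')\le(1+\lambda)\zeta(A)-\gamma\,t(A)+\Gamma\delta^2 .$$

By (6), we can fix $\lambda$ so that $\lambda\zeta(A)\le\gamma t(A)/2$ for all $A$. Put $H(A)=\Gamma\|u-\bar u_A\|_X^2+\zeta(A)$. The Pythagorean identity gives $H(A')\le H(A)-\gamma t(A)/2$. By (2) and (6), $H$ is equivalent to $t$, with constants depending on $\theta$. So $H$ contracts, which proves part 1.

**Instance optimality.** Put $\kappa=1/(4C_2)$. By linear convergence, fix $n$ such that $t(A_{\ell+n})\le\kappa\,t(A_\ell)$ for all $\ell$.

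Given $\mathbf T^*$, put $A^*=N_r(\Lambda(\mathbf T^*))$. By Lemma 4, $u_\alpha=(u-x)_\alpha$ for $\alpha\notin A^*$ and every $x\in X(\mathbf T^*)$. Hence
$$\#A^*\lesssim\#\mathbf T^*,\qquad t(A^*)\lesssim k\,E(\mathbf T^*)^2. \tag{8}$$

Suppose that $t(A^*)<\kappa\,t(A_L)$ for some $L$. For $\ell<L$, consider
$$M_\ell^*=(A^*\cap A_{\ell+n})\setminus A_\ell .$$
The set $A_\ell\cup M_\ell^*$ is lower. Every index outside it lies outside $A^*$ or outside $A_{\ell+n}$. Since $t(A_L)\le t(A_\ell)$,
$$t(A_\ell\cup M_\ell^*)\le t(A^*)+t(A_{\ell+n})\le\frac{t(A_\ell)}{2C_2}.$$
By (7), the indicators of step $\ell$ satisfy $\eta(M_\ell^*)^2\ge t(A_\ell)/(2C_2)\ge2\theta\eta_\ell^2$. So (5) applies with $M^*=M_\ell^*$.

An index belongs to $M_\ell^*$ only during the $n$ steps before the algorithm adds it. Therefore
$$\#A_L-\#A_0\le\frac2\theta\sum_{\ell<L}\#M_\ell^*\le\frac{2n}\theta\,\#A^* .$$

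As $A_0\subset A^*$, we conclude that $\#A_L>(1+2n/\theta)\#A^*$ forces $t(A_L)\le t(A^*)/\kappa$. Together with (8) and $\#\mathbf T_L\simeq\#A_L$, this proves part 2. ∎

## 7. Proof of Theorem 2

Now let $-\Delta u=f\in L^2(\Omega)$, and let $u_{\mathcal T}\in S(\mathcal T)$ be the Galerkin solution. With $h_T=|T|^{1/d}$, put
$$\eta(\mathcal T;T)^2=h_T^2\|f+\Delta u_{\mathcal T}\|_T^2+h_T\|[\partial_nu_{\mathcal T}]\|_{\partial T\cap\Omega}^2,\qquad \operatorname{osc}(T)=h_T\min_{P\in\mathbb P_{p-1}}\|f-P\|_T .$$
For sets of elements we sum the squares. In this section, constants may also depend on the marking and refinement parameters.

We use four known facts. The first three are in [CKNS, CFPP].

* **(E1)** $\eta(\mathcal T)^2\simeq\|\nabla(u-u_{\mathcal T})\|^2+\operatorname{osc}(\mathcal T)^2$. In particular, refinement increases $\eta$ by at most a constant factor.
* **(E2)** If $\mathcal T'$ refines $\mathcal T$, then $\eta(\mathcal T)\le\eta(\mathcal T')+C_3\,\eta(\mathcal T;\mathcal T\setminus\mathcal T')$. This combines stability and discrete reliability, with $C_3^2=1+C_{\rm stab}^2C_{\rm drel}^2$. The threshold in Theorem 2(a) is $\theta<C_3^{-2}$.
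* **(E3)** Dörfler marking, $\eta(\mathcal T_\ell;\mathcal M_\ell)^2\ge\theta\eta(\mathcal T_\ell)^2$, gives $\eta(\mathcal T_{\ell+n})\lesssim\varrho^n\eta(\mathcal T_\ell)$ with $\varrho<1$.
* **(E4)** (Veeser [Ve]) $\|\nabla(u-u_{\mathcal T})\|^2\simeq\sum_{T\in\mathcal T}\min_{P\in\mathbb P_p}\|\nabla(u-P)\|_T^2$.

By (E1) and (E4), $\eta(\mathcal T)^2$ is equivalent to a sum over $T\in\mathcal T$ of nonnegative numbers that depend only on $T$. Each element of $\mathcal T^*\wedge\mathcal T''$ is an element of $\mathcal T^*$ or of $\mathcal T''$. Hence
$$\eta(\mathcal T^*\wedge\mathcal T'')\lesssim\eta(\mathcal T^*)+\eta(\mathcal T'').$$

Fix $\mathcal T^*$ and put $N=\#\mathcal T^*-\#\mathcal T_0$. By (E1) we may assume $N\ge1$. The numbers $a_\ell=\#(\mathcal T^*\wedge\mathcal T_\ell)-\#\mathcal T_0$ are nondecreasing and lie in $[0,N]$.

For $\ell\le\ell'$, the mesh $\mathcal T'=\mathcal T_\ell\vee(\mathcal T^*\wedge\mathcal T_{\ell'})$ arises from $\mathcal T_\ell$ by exactly $a_{\ell'}-a_\ell$ bisections. By (E1) and (E2), the set $\mathcal R=\mathcal T_\ell\setminus\mathcal T'$ satisfies
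$$\eta(\mathcal T_\ell)\le C\big(\eta(\mathcal T^*)+\eta(\mathcal T_{\ell'})\big)+C_3\,\eta(\mathcal T_\ell;\mathcal R),\qquad\#\mathcal R\le a_{\ell'}-a_\ell. \tag{9}$$

**(a) Dörfler marking.** Suppose $\eta(\mathcal T^*)<c\,\eta(\mathcal T_L)$, and take $\ell<L$ and $\ell'=\ell+n$. By (E1) and (E3), for fixed small $c$ and large $n$, the first term on the right of (9) is at most $(1-C_3\sqrt\theta)\,\eta(\mathcal T_\ell)$.

Then $\mathcal R$ satisfies the Dörfler criterion, so $\#\mathcal M_\ell\lesssim a_{\ell+n}-a_\ell$. The closure estimate gives
$$\#\mathcal T_L-\#\mathcal T_0\lesssim\sum_{\ell<L}(a_{\ell+n}-a_\ell)\le nN .$$
This is the contrapositive of the claim.

**(b) Maximum marking.** Let $m_\ell=\max_T\eta(\mathcal T_\ell;T)^2$. The marked elements are those with $\eta(\mathcal T_\ell;T)^2\ge\theta m_\ell$.

We first recall discrete efficiency [MNS]. Let $\omega_T$ be the union of a marked element $T$ and its face neighbours. Local efficiency bounds $\eta(\mathcal T_\ell;T)$ by a constant times the sum of $\operatorname{osc}(\omega_T)$ and the $H^{-1}(\omega_T)$-norm of the residual with $f$ projected. If $\omega_T$ is refined sufficiently often, (4) on $\omega_T$ then gives
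$$\eta(\mathcal T_\ell;T)^2\lesssim\|\nabla(u_{\mathcal T_{\ell+1}}-u_{\mathcal T_\ell})\|_{\omega_T}^2+\operatorname{osc}(\omega_T)^2 .$$
Bisection multiplies the squared oscillation of an element by at most $2^{-2/d}$. So both terms telescope when summed over $T$ and $\ell$, the first by Galerkin orthogonality. Therefore
$$\sum_{\ell\ge L}\eta(\mathcal T_\ell;\mathcal M_\ell)^2\lesssim\eta(\mathcal T_L)^2\qquad\text{for all }L. \tag{10}$$
In particular, $m_\ell\to0$.

Take any $\varepsilon>\eta(\mathcal T^*)^2$. For a constant $C_4\ge1$ chosen next, put $\lambda_j=(2C_4)^j\varepsilon/N$. Let $\ell_j$ be the first step with $m_\ell\le\lambda_j$, and put $y_j=\eta(\mathcal T_{\ell_j})^2$. Then $\ell_0\ge\ell_1\ge\dots\ge\ell_J=0$ for some $J$.

Apply (E2) to $\mathcal T_{\ell_0}$ and $\mathcal T_{\ell_0}\vee\mathcal T^*$, and apply (9) with $(\ell,\ell')=(\ell_j,\ell_{j-1})$. For $C_4$ depending only on the constants in (E1), (E2) and (9), we get
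$$y_0\le C_4(\varepsilon+\lambda_0N)=2C_4\varepsilon,\qquad y_j\le C_4\big(\varepsilon+y_{j-1}+\lambda_j(a_{\ell_{j-1}}-a_{\ell_j})\big)\quad(j\ge1).$$
Divide by $\lambda_j$ and sum over $j$. Since $C_4/\lambda_j=1/(2\lambda_{j-1})$, the sum $W=\sum_{j=0}^Jy_j/\lambda_j$ satisfies $W\le4C_4N+W/2$. Thus $W\le8C_4N$.

For $\ell_j\le\ell<\ell_{j-1}$, every marked element has squared indicator at least $\theta\lambda_{j-1}$. By (10) and the closure estimate,
$$\#\mathcal T_{\ell_0}-\#\mathcal T_0\lesssim\sum_{j=1}^J\frac{y_j}{\theta\lambda_{j-1}}\lesssim N .$$
So if $\#\mathcal T_L-\#\mathcal T_0\ge CN$ with $C$ large, then $L\ge\ell_0$. By (E1), $\eta(\mathcal T_L)^2\lesssim y_0\lesssim\varepsilon$. The constants do not depend on $\varepsilon$, so we may let $\varepsilon\downarrow\eta(\mathcal T^*)^2$. ∎
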